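\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[$\Phi^4$ fields below spectral dimension four]{$\Phi^4$ fields on Sierpi\'nski carpets and related spaces of spectral dimension less than four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a non-Gaussian Euclidean field with quartic interaction on every generalized Sierpi\'nski carpet of spectral dimension $d_s<4$. The field is a subsequential limit of ferromagnetic lattice models in which only the mass is renormalized. Every coupling constant is allowed if the renormalized mass is large enough. The construction extends to all symmetric Markov semigroups on probability spaces whose kernel is $O(t^{-d_s/2})$ with $d_s<4$, and it gives reflection positive fields on fractal space-times.
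\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For $\lambda>0$, the $\Phi^4$ field on $\R^N$ is the random distribution with formal law
\begin{equation}\label{formal}
\frac1Z\exp\left(-\frac12\la\phi,L\phi\ra-\int\Big(\frac\lambda4\phi^4+\frac r2\phi^2\Big)d\mu\right)d\phi ,
\end{equation}
where $L=-\Delta$ and $\mu$ is the Lebesgue measure. To give a meaning to \eqref{formal}, one replaces the space by a finite lattice and lets the mesh go to zero, while the bare mass $r$ is tuned so that a non-degenerate limit exists. For $N=2,3$ this produces non-Gaussian fields \cite{GJ}. For $N\ge4$, the scaling limits of the translation invariant nearest neighbor models are Gaussian \cite{Ai,Fr,ADC}.

Fractals provide spaces whose dimension lies between the integers. There the role of $N$ is played by the spectral dimension $d_s=2d_h/d_w$, where $d_h$ is the Hausdorff dimension and $d_w$ the walk dimension. Power counting predicts that a non-Gaussian field exists whenever $d_s<4$, and we prove this prediction. We write the proof for generalized Sierpi\'nski carpets, but it uses nothing about the space beyond an upper bound on the heat kernel. The general statement is Theorem \ref{general}.

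Below, $H^{-\alpha}$ is the completion of $L^2$ for the norm $\|(1+L)^{-\alpha/2}\cdot\|_2$, and $\kappa_4(Y)=\E Y^4-3(\E Y^2)^2$. Lattice approximations are described in Definition \ref{approx}.

\begin{theorem}\label{main}
Let $K$ be a generalized Sierpi\'nski carpet with normalized Hausdorff measure $\mu$, Laplacian $\Delta=-L$ and spectral dimension $d_s<4$. Let $\max(d_s,2)<d<4$. Then $K$ admits lattice approximations of dimension $d$. For each such approximation $(V_n)$ there are constants $g_0,C>0$ with the following property. If $\lambda>0$ and $m\ge1$ satisfy
\[
g:=\lambda\, m^{d/2-2}\le g_0,
\]
then there are functions $r_n:V_n\to\R$ such that the fields $\phi_n$ with law \eqref{formal} on $V_n$ and bare mass $r_n$ satisfy
\begin{equation}\label{rencond}
\int_K\E\big(\phi_n(x)\phi_n(y)\big)\,d\mu(y)=\frac1m,\qquad x\in K,
\end{equation}
and are tight in $H^{-\alpha}$ for every $\alpha>d/2-1$. Every limit point $\Phi$ has the following properties.
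\begin{enumerate}
\item Its law is even, and $\E e^{\Phi(f)}\le e^{\|f\|_2^2/(2m)}$ for $f\in L^2(K,\mu)$.
\item Its covariance operator $S$ satisfies $\|S-(m+L)^{-1}\|_{2\to2}\le Cg/m$.
\item For every bounded nonzero $f\ge0$ one has $\kappa_4(\Phi(f))<0$, so that $\Phi(f)$ is not Gaussian. Moreover,
\[
\Big|\kappa_4(\Phi(f))+6\lambda\|(m+L)^{-1}f\|_4^4\Big|\le C\lambda\sqrt g\,m^{-4}\|f\|_4^4 .
\]
\end{enumerate}
\end{theorem}

The theorem covers all generalized carpets in $\R^3$ and $\R^4$. Their spectral dimensions come arbitrarily close to $4$, see \cite[Section 5]{BB}. Condition \eqref{rencond} is the usual renormalization at zero momentum, imposed at every point because a fractal is not homogeneous. Properties (2) and (3) say that the two-point and four-point functions have the leading terms predicted by \eqref{formal}. As in the Euclidean constructions \cite{BFS2,GH,DGR}, the field is obtained along a subsequence. We do not prove uniqueness of the limit, and we do not treat large $g$.

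The use of fractals to define field theories of non-integer dimension beyond perturbation theory was proposed by G. Eyink \cite{Ey}, who analyzed models with hierarchical propagators. In dimension three, the field has been constructed by phase cell expansions \cite{GJ}, by correlation inequalities \cite{BFS2}, and by stochastic quantization \cite{Ha,GH}. The last method also works on closed manifolds \cite{BDFT}. It reaches the whole subcritical range on flat space, where the effective dimension is varied through the noise or through a fractional Laplacian \cite{CMW,DGR}. These works rely on translation invariance or on a smooth structure. On spaces with sub-Gaussian heat kernels, the closest work we know is that of H. Chen and Y. Yang \cite{CY}. They construct invariant measures for Wick renormalized stochastic quantization equations, under a condition involving $d_h$, $d_w$ and the H\"older exponent of the heat kernel. Wick ordering no longer removes all divergences when $d_s\ge3$, and the number of divergent diagrams is unbounded as $d_s\to4$. For other nonlinear models on fractals, see \cite{AK,BCCK}.

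Our Green kernel estimates resemble those in the construction of fractional Gaussian fields by F. Baudoin and C. Lacaux \cite{BL}. They write the kernel of $(-\Delta)^{-s}$ as a time integral of the heat kernel, cut the integral at a time adapted to the problem, and estimate the two parts separately. In particular they show that the rows of this kernel are bounded in $L^2$ when $s>d_h/(2d_w)$. For $s=1$ this is the condition $d_s<4$, and the squared norm of a row is the bubble diagram, which controls the $\Phi^4$ interaction. We prove that the \emph{interacting} two-point function also has a time integral representation, that it can be cut in the same way, and that its rows obey the same bound.

Several ingredients are borrowed. The correlation inequalities are those of Brydges, Fr\"ohlich and Sokal \cite{BFS1}. Differential inequalities for the susceptibility with a bubble as error term go back to \cite{Ai,AG}. The mass serves as a scale parameter in \cite{BD}, and two-sided inequalities combined with an effective random walk replace the lace expansion in \cite{DP,DMPS}. Lemma \ref{bubble} is in the spirit of Nash's argument \cite{Na}. The new ingredients are a position dependent flow of the mass, and a Dirichlet form built from the two-point function whose inverse satisfies linear inequalities along this flow.

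The plan is the following. In Section 2 we split the free Green kernel and build lattice approximations. Section 3 concerns finite networks. Its main result, Theorem \ref{finite}, provides a bare mass for which \eqref{rencond} holds and
\[
\sup_x\int\big(\E\,\phi(x)\phi(y)\big)^2d\mu(y)\le Cm^{d/2-2},
\]
uniformly in the mesh. In Section 4 we prove Theorem \ref{main} and study the regularity of the field. Section 5 deals with general spaces and with reflection positivity.

\section{Green kernels on the Sierpi\'nski carpet}

\subsection{Definition of the carpet and heat kernel bound}

Divide $[0,1]^N$ into $l^N$ equal cubes, and keep a proper subfamily satisfying the symmetry, connectedness, non-diagonality and border conditions of \cite{BB,BBKT}. Iterating this operation defines a generalized Sierpi\'nski carpet $K$. Let $\mu$ be its Hausdorff measure, normalized by $\mu(K)=1$. By \cite{BB,BBKT}, the Brownian motion on $K$ has a self-adjoint semigroup $P_t=e^{-tL}$ with a continuous symmetric kernel $p_t\ge0$, and
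\begin{equation}\label{heat}
\int_Kp_t(x,y)\,d\mu(y)=1,\qquad p_t(x,y)\le A_0t^{-d_s/2},\qquad x,y\in K,\quad 0<t\le1.
\end{equation}
Since $d_w\ge2$, we have $d_s\le d_h<N$. By \eqref{heat} the operators $P_t$ are compact, so $L$ has an orthonormal basis $(e_j)_{j\ge1}$ of bounded eigenfunctions.

We fix $d$ as in Theorem \ref{main} and put
\[
\delta=2-\frac d2\in(0,1),\qquad R_t=(t^{-1}+L)^{-1}=\int_0^\infty e^{-u/t}P_u\,du .
\]
Kernels and norms are always taken with respect to $\mu$, and $\|\cdot\|$ is the operator norm on $L^2$. A function is identified with the corresponding multiplication operator. Two orders on operators will be used: $\le$ compares kernels pointwise, whereas $\preceq$ compares quadratic forms.

\subsection{Splitting the Green kernel}

\begin{lemma}\label{splitfree}
With $A=A_0d/(d-2)$, one has
\begin{equation}\label{split}
\la f,(1+L)^{-1}f\ra\le s\|f\|_2^2+As^{\delta-1}\|f\|_1^2,\qquad f\in L^2,\quad 0<s\le1 .
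\end{equation}
\end{lemma}

\begin{proof}
The left side equals $\int_0^\infty e^{-u}\la f,P_uf\ra du$. For $u\le s$ we use $\la f,P_uf\ra\le\|f\|_2^2$. For $u>s$ we use $\la f,P_uf\ra\le A_0(u\wedge1)^{-d/2}\|f\|_1^2$, together with
\[
\int_s^\infty e^{-u}(u\wedge1)^{-d/2}du\le\frac2{d-2}s^{1-d/2}+1\le\frac d{d-2}s^{\delta-1}.\qedhere
\]
\end{proof}

\subsection{Lattice approximations}

A \emph{network} is a finite set $V$ with masses $\mu_x>0$ and conductances $c_{xy}=c_{yx}\ge0$. Its operator is
\[
Lf(x)=\frac1{\mu_x}\sum_yc_{xy}(f(x)-f(y)).
\]
On a network, \eqref{formal} defines a probability measure on $\R^V$ for every function $r:V\to\R$.

\begin{definition}\label{approx}
Let $(V_n)$ be networks whose vertices are the cells of finite measurable partitions of $K$, with masses given by $\mu$. Let $L_n$ be their operators, and let $E_n$ be the orthogonal projection of $L^2(K,\mu)$ onto $L^2(V_n)$. We call $(V_n)$ a lattice approximation of dimension $d$ if
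\begin{enumerate}
\item the operators $L_n$ satisfy \eqref{split} with a constant $A$ independent of $n$;
\item $(a+L_n)^{-1}E_n\to(a+L)^{-1}$ strongly, for every $a>0$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{existapprox}
Lattice approximations of dimension $d$ exist.
\end{proposition}

\begin{proof}
{\bf Step 1: The cells.} Let $F=(e_1,\dots,e_n):K\to\R^n$, let $0<\tau\le1$, and set
\[
\sigma(x)^2=\tau+\int p_\tau(x,y)|F(x)-F(y)|^2d\mu(y).
\]
Then $\int\sigma^2d\mu\le C_n\tau$, where $C_n=1+2\sum_{j\le n}\la e_j,Le_j\ra$. Markov's inequality and \eqref{heat} give
\begin{equation}\label{ballmass}
\mu\{y:|F(y)-F(x)|\le2\sigma(x)\}\ge\frac{\tau^{d_s/2}}{2A_0}.
\end{equation}
Let $O_x\subset\R^n$ be the closed ball with center $F(x)$ and radius $4\sigma(x)$. We select points $x_1,x_2,\dots$ successively. Among the $x$ for which $O_x$ misses the balls already selected, we take one for which $\sigma(x)$ is at most twice the infimum. By \eqref{ballmass} the selection stops after finitely many steps.

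Assign each $y\in K$ to the index $i$ for which $F(x_i)$ is nearest to $F(y)$, taking the least index in case of a tie. This defines a partition $V_n$. Since the selected balls are disjoint, the $i$-th cell contains the set \eqref{ballmass} with $x=x_i$. Given $y$, let $O_{x_i}$ be the first selected ball that meets $O_y$. Then $\sigma(x_i)\le2\sigma(y)$, hence $|F(y)-F(x_i)|\le12\sigma(y)$. It follows that $\|F-E_nF\|_2^2\le144C_n\tau$.

Now take $\tau=\eta_n^{d/d_s}$. Since $d>d_s$, we can choose $\eta_n\le1/2$ tending to zero so fast that $C_n\tau/\eta_n\to0$. Then every cell has mass at least $\eta_n^{d/2}/(2A_0)$, and
\begin{equation}\label{fine}
\|e_j-E_ne_j\|_2^2=o(\eta_n)\qquad\text{for each }j .
\end{equation}

{\bf Step 2: The conductances.} Write $\eta=\eta_n$ and $L^\eta=(1-P_\eta)/\eta$. For cells $x,y$, put $c_{xy}=\eta^{-1}\la1_x,P_\eta1_y\ra$. Then $L_n=E_nL^\eta$ on $L^2(V_n)$. The inequality $1-e^{-u}\ge u/(1+u)$ gives $(1+L^\eta)^{-1}\preceq(1+L)^{-1}+\eta$. Hence, for $f\in L^2(V_n)$,
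\begin{align*}
\la f,(1+L_n)^{-1}f\ra&=\sup_{u\in L^2(V_n)}\big(2\la f,u\ra-\la u,(1+L^\eta)u\ra\big)\\
&\le\la f,(1+L)^{-1}f\ra+\eta\|f\|_2^2 .
\end{align*}
If $s\ge2\eta$, we apply Lemma \ref{splitfree} at time $s/2$. If $s<2\eta$, we apply it at time $\eta$ and use $\|f\|_2^2\le2A_0\eta^{-d/2}\|f\|_1^2$ and $\eta^{\delta-1}\le2s^{\delta-1}$. In both cases we obtain \eqref{split} for $L_n$, with a constant depending only on $A_0$ and $d$.

{\bf Step 3: Convergence.} The function $u=(a+L^\eta)^{-1}e_j$ is a multiple of $e_j$, and it converges to $(a+L)^{-1}e_j$ as $n\to\infty$. The function $u_n=(a+L_n)^{-1}E_ne_j$ is the orthogonal projection of $u$ onto $L^2(V_n)$ for the scalar product $\la\cdot,(a+L^\eta)\cdot\ra$. Therefore
\[
a\|u-u_n\|_2^2\le(a+\eta^{-1})\|u-E_nu\|_2^2,
\]
which tends to zero by \eqref{fine}. All the resolvents have norm at most $1/a$, so the convergence extends to $L^2(K,\mu)$.
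\end{proof}

\section{Interacting Green kernels on finite networks}

In this section we fix a network $V$ with operator $L$, and a number $\lambda>0$. We write $\E_r$ and $Z(r)$ for the expectation and the normalizing constant in \eqref{formal}, and we set $\phi(f)=\la\phi,f\ra$. Let $S=S_r$ be the operator with kernel $\E_r(\phi_x\phi_y)$. Let $B$ be the operator with kernel $S(x,y)^2$, and put
\[
b=\max_x\int S(x,y)^2d\mu(y).
\]
By the Schur test, $\|B\|\le b$.

\subsection{Reminders on correlation inequalities}

We take for granted the Griffiths inequalities \cite{Gi,GJ}. They state that, for a ferromagnetic pair interaction with even single site measures, monomials in $\phi$ have nonnegative expectations and nonnegative covariances. In particular, the expectation of a monomial is a nonincreasing function of $r$.

The three lemmas below come from \cite{BFSp,BFS1}. We include proofs because our masses and weights depend on the site. The proof of the first one uses the generator method of \cite{BHS}.

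Let $(X_s)$ be the Markov chain with generator $-L$, and let $\ell^s_z=\mu_z^{-1}\int_0^s1_{X_u=z}\,du$ be its local times. For $\ell\in[0,\infty)^V$, put
\[
\omega_r(\ell)=\frac{Z(r+2\lambda\ell)}{Z(r)}\exp\Big(-\int(\lambda\ell^2+r\ell)\,d\mu\Big).
\]
These weights satisfy
\begin{equation}\label{cocycle}
\omega_r(\ell+\ell')=\omega_r(\ell)\,\omega_{r+2\lambda\ell}(\ell').
\end{equation}
Define measures $\rho_{xy}$ on $[0,\infty)^V$ by
\[
\int\Psi\,d\rho_{xy}=\frac1{\mu_y}\mathbf E_x\int_0^\infty\Psi(\ell^s)\,\omega_r(\ell^s)\,1_{X_s=y}\,ds .
\]

\begin{lemma}
For every polynomial $F$,
\begin{equation}\label{rw}
\E_r(\phi_xF)=\sum_y\int\E_{r+2\lambda\ell}\Big(\frac{\partial F}{\partial\phi_y}\Big)\rho_{xy}(d\ell).
\end{equation}
In particular, $\rho_{xy}$ has total mass $S(x,y)$. This mass is positive exactly when $x$ and $y$ are in the same connected component.
\end{lemma}

\begin{proof}
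Let $\mathcal V(q)=\int(\frac\lambda4q^2+\frac r2q)d\mu$, and let
\[
W=Z(r)^{-1}\exp\big(-\tfrac12\la\phi,L\phi\ra-\mathcal V(\phi^2+2\ell)\big).
\]
Integration against $Wd\phi$ is $\omega_r(\ell)\E_{r+2\lambda\ell}$. Put $u(x,\ell)=\int\phi_xFWd\phi$ and $v(x,\ell)=\int(\partial_{\phi_x}F)Wd\phi$. We have $\partial_{\phi_x}W=-\mu_x(L\phi)_xW+\phi_x\partial_{\ell_x}W$, so an integration by parts gives
\[
(-L+\mu_x^{-1}\partial_{\ell_x})u(x,\ell)=-\mu_x^{-1}v(x,\ell).
\]
The operator on the left is the generator of $(X_s,\ell^s)$. Since $\int\ell^sd\mu=s$, both $u(X_s,\ell^s)$ and $v(X_s,\ell^s)$ are $O(e^{-cs^2})$ for some $c>0$. Dynkin's formula now gives \eqref{rw}.
\end{proof}

\begin{lemma}
For $v\ge0$, the derivative $\partial_vS=\frac d{d\theta}\big|_{\theta=0}S_{r+\theta v}$ satisfies
\begin{equation}\label{deriv}
S\,(v-3\lambda Bv)\,S\le-\partial_vS\le SvS,
\end{equation}
where $Bv$ denotes the function obtained by applying $B$ to $v$.
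\end{lemma}

\begin{proof}
Let $U(x_1,\dots,x_4)$ be the joint cumulant of $\phi_{x_1},\dots,\phi_{x_4}$. Differentiating \eqref{formal}, we find
\begin{equation}\label{derivexact}
-\partial_vS(x,y)=(SvS)(x,y)+\frac12\int U(x,y,z,z)v(z)\,d\mu(z).
\end{equation}
By \eqref{rw}, with $\{i,j,k\}=\{2,3,4\}$,
\begin{equation}\label{ursell}
-U(x_1,\dots,x_4)=\sum_{i=2}^4\int(S-S_{r+2\lambda\ell})(x_j,x_k)\,\rho_{x_1x_i}(d\ell).
\end{equation}
Hence $U\le0$, which proves the upper bound in \eqref{deriv}. Integrating this bound and using monotonicity in $r$, we get
\begin{equation}\label{first}
0\le S-S_{r+v}\le SvS .
\end{equation}
Next, the Markov property at a visit to $z$ and \eqref{cocycle} give
\begin{equation}\label{moment1}
\int\ell_z\,\rho_{xy}(d\ell)=\int S_{r+2\lambda\ell}(z,y)\,\rho_{xz}(d\ell)\le S(x,z)S(z,y).
\end{equation}
Inserting \eqref{first} and \eqref{moment1} in \eqref{ursell} yields
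\begin{equation}\label{tree}
0\le-U(x_1,\dots,x_4)\le6\lambda\int\prod_{i=1}^4S(x_i,w)\,d\mu(w).
\end{equation}
With \eqref{derivexact}, this proves the lower bound.
\end{proof}

\begin{lemma}\label{cumulant}
For every function $f$ and every $k\ge1$,
\begin{equation}\label{gauss}
\E_r\phi(f)^{2k}\le(2k-1)!!\,\la|f|,S|f|\ra^k.
\end{equation}
If $f\ge0$, then
\begin{equation}\label{k4}
6\lambda(1-9\lambda b)\|Sf\|_4^4\le-\kappa_4(\phi(f))\le6\lambda\|Sf\|_4^4 .
\end{equation}
\end{lemma}

\begin{proof}
By the Griffiths inequalities, replacing $f$ by $|f|$ can only increase the moments, so we assume $f\ge0$. The measure $\rho=\iint f(x)f(y)\rho_{xy}\,d\mu(x)d\mu(y)$ has mass $\la f,Sf\ra$, and \eqref{rw} gives
\begin{equation}\label{recursion}
\E_r\phi(f)^{2k}=(2k-1)\int\E_{r+2\lambda\ell}\,\phi(f)^{2k-2}\rho(d\ell).
\end{equation}
Monotonicity in $r$ and induction prove \eqref{gauss}. The upper bound in \eqref{k4} follows from \eqref{tree}.

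For the lower bound, let $h=Sf$. Using \eqref{first} and \eqref{moment1} inside the identity in \eqref{moment1}, we obtain
\[
h^2-2\lambda B(h^2)\le\int\ell\,\rho(d\ell)\le h^2 .
\]
The Markov property at two visits, which can occur in either order, gives in the same way
\[
\int\ell_z\ell_w\,\rho(d\ell)\le2h(z)S(z,w)h(w).
\]
For $v\ge0$ and $0\le\theta\le1$, \eqref{first} implies $S_{r+\theta v}vS_{r+\theta v}\ge SvS-2\theta SvSvS$. Integrating the lower bound of \eqref{deriv} in $\theta$, we get
\[
S-S_{r+v}\ge SvS-SvSvS-3\lambda S(Bv)S.
\]
We take $v=2\lambda\ell$ and integrate with respect to $\rho$. By \eqref{recursion} with $k=2$,
\[
-\frac13\kappa_4(\phi(f))=\int\la f,(S-S_{r+2\lambda\ell})f\ra\rho(d\ell)\ge2\lambda\|h\|_4^4-(4+8+6)\lambda^2\la h^2,B(h^2)\ra .
\]
Since $\|B\|\le b$, this is the lower bound in \eqref{k4}.
\end{proof}

\subsection{Splitting the interacting Green kernel}

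We now prove the estimate on which the paper rests. As before, $R_t=(t^{-1}+L)^{-1}$.

\begin{theorem}\label{finite}
Suppose that the network satisfies \eqref{split}, with $0<\delta<1$. Let $0<T\le1$, put
\[
C_0=\frac{512}{\delta^2},\qquad\eps=\frac{6C_0}\delta\lambda AT^\delta,
\]
and assume that $\eps\le\delta/200$. Then there is a function $r$, invariant under the automorphisms of the network, such that
\begin{equation}\label{conclusion}
S1=T,\qquad\|S-R_T\|\le12\eps T,\qquad b\le C_0AT^\delta .
\end{equation}
Moreover, for every $0<t\le T$ one can write $S=S'+S''$, where $S'$ and $S''$ have nonnegative kernels and
\begin{equation}\label{splitint}
\|S'-R_t\|\le13\eps t,\qquad S''(x,y)\le\frac{3C_0}{1-\delta}At^{\delta-1}.
\end{equation}
\end{theorem}

The proof starts from a very large mass and lowers it gradually. Set
\[
\chi=S1>0,\qquad D=\chi-S .
\]
Then $D$ is the operator of a Dirichlet form:
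\begin{equation}\label{dirichlet}
\la f,Df\ra=\frac12\iint S(x,y)(f(x)-f(y))^2d\mu(x)d\mu(y).
\end{equation}
Both $\ker D$ and $\ker L$ consist of the functions that are constant on connected components. The inverses $D^{-1}$ and $L^{-1}$ are taken on $\mathcal H=(\ker L)^\perp$.

For $a\in[-2\eps,2\eps]^V$ and a small $t_0\in(0,T)$, consider the differential equation in $\R^V$
\begin{equation}\label{flow}
t\,\partial_tr_t=-\frac1{\chi_t},\qquad r_{t_0}=\frac{e^{-a}}{t_0}.
\end{equation}
Here $S_t,\chi_t,D_t,b_t$ are the quantities associated with $r_t$. The right side is a smooth function of $r_t$, so there is a unique local solution. If $\lambda$ and $a$ were zero, the solution would be $r_t=1/t$, with $S_t=R_t$.

We need four lemmas. The first one fixes $t_0$, which may depend on the network.

\begin{lemma}\label{initial}
If $t_0$ is small enough, then for all $a\in[-2\eps,2\eps]^V$,
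\[
\Big|\log\frac{\chi_{t_0}}{t_0}-a\Big|\le\eps,\qquad e^{-5\eps}(L^{-1}+t_0)\preceq t_0^2D_{t_0}^{-1}\preceq e^{5\eps}(L^{-1}+t_0).
\]
In addition, $b_{t_0}<C_0At_0^\delta$, $S_{t_0}(x,y)\le At_0^{\delta-1}$ and $t_0\|L\|\le\eps$.
\end{lemma}

\begin{proof}
The field $\psi=\phi/\sqrt{t_0}$ has density proportional to
\[
\exp\Big(-\frac12\la\psi,(e^{-a}+t_0L)\psi\ra-\frac{\lambda t_0^2}4\int\psi^4d\mu\Big).
\]
Thus $S_{t_0}=t_0e^a-t_0^2e^aLe^a+O(t_0^3)$ as $t_0\to0$, uniformly in $a$. It follows that $\chi_{t_0}/t_0\to e^a$, that $S_{t_0}(x,y)=O(t_0)$, and that $b_{t_0}=O(t_0^2)$. By \eqref{dirichlet},
\[
t_0^{-2}\la f,D_{t_0}f\ra\longrightarrow\frac12\sum_{x,y}e^{a_x+a_y}c_{xy}(f(x)-f(y))^2.
\]
This limit lies between $e^{-4\eps}\la f,Lf\ra$ and $e^{4\eps}\la f,Lf\ra$. Since $\mathcal H$ has finite dimension, all the assertions follow.
\end{proof}

Call an interval $[t_0,t_1]\subset[t_0,T]$ \emph{good} if the solution of \eqref{flow} exists on it and satisfies
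\begin{equation}\label{good}
b_t\le C_0At^\delta,\qquad|\log(\chi_t/t)|\le5\eps .
\end{equation}
Put $\beta_t=6C_0\lambda At^\delta$. Then $\beta_t<1$ for $t\le T$, and $\int_0^T\beta_t\,dt/t=\eps$.

\begin{lemma}\label{chi}
On a good interval,
\begin{equation}\label{riccati}
(1-\beta_t)\,S_t\chi_t^{-1}S_t\le t\,\partial_tS_t\le S_t\chi_t^{-1}S_t ,
\end{equation}
and $|\log(\chi_t/t)-a|\le2\eps$. In particular, $|\log(\chi_t/t)|\le4\eps$.
\end{lemma}

\begin{proof}
By \eqref{flow}, $t\,\partial_tS_t=-\partial_vS_t$ with $v=1/\chi_t$. By \eqref{good},
\[
3\lambda Bv\le3\lambda b_te^{10\eps}v\le\beta_tv,
\]
so \eqref{riccati} follows from \eqref{deriv}. Now $S_t\chi_t^{-1}S_t1=\chi_t$. Applying \eqref{riccati} to the constant function $1$ therefore gives
\[
-\beta_t\le t\,\partial_t\log(\chi_t/t)\le0.
\]
We integrate and use Lemma \ref{initial}.
\end{proof}

The error in \eqref{riccati} is only controlled pointwise. Formula \eqref{dirichlet} converts it into an error between quadratic forms, and this is the reason for introducing $D$.

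\begin{lemma}\label{operator}
On a good interval, $\|S_t-R_t\|\le12\eps t$.
\end{lemma}

\begin{proof}
We omit the index $t$. The symmetric kernel $S\chi^{-1}S$ has row integrals $\chi$. The operator associated with it as in \eqref{dirichlet} is therefore
\[
\chi-S\chi^{-1}S=2D-D\chi^{-1}D.
\]
Multiplying \eqref{riccati} by $\frac12(f(x)-f(y))^2$ and integrating, we get
\[
(1-\beta)(2D-D\chi^{-1}D)\preceq t\,\partial_tD\preceq2D-D\chi^{-1}D .
\]
Let $\Pi$ be the orthogonal projection onto $\mathcal H$, and let $J=2D^{-1}-\Pi\chi^{-1}\Pi$. We multiply the last display by $D^{-1}$ on both sides. Since $J\preceq2D^{-1}$, this gives, on $\mathcal H$,
\[
-J\preceq t\,\partial_t(D^{-1})\preceq-(1-\beta)J\preceq-J+2\beta D^{-1}.
\]
Thus $Y=t^2D^{-1}$ satisfies the linear inequalities
\[
\Pi\frac t\chi\Pi\preceq\partial_tY\preceq\Pi\frac t\chi\Pi+\frac{2\beta}tY .
\]
By Lemma \ref{chi}, $e^{-4\eps}\le t/\chi\le e^{4\eps}$. We apply Gronwall's lemma to $\la f,Yf\ra$ for each $f\in\mathcal H$, with the initial bounds of Lemma \ref{initial}, and obtain
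\[
e^{-5\eps}(L^{-1}+t)\preceq Y\preceq e^{7\eps}(L^{-1}+t).
\]
Inversion reverses the order of positive definite operators, and $t^2(L^{-1}+t)^{-1}=t-R_t$. Hence
\[
e^{-7\eps}(t-R_t)\preceq D\preceq e^{5\eps}(t-R_t).
\]
This holds on all of $L^2(V)$, because the three operators vanish on $\ker L$. Since $0\preceq t-R_t\preceq t$, we have $\|D-(t-R_t)\|\le7\eps t$. Also $|\chi-t|\le5\eps t$. The lemma follows from the identity $S-R_t=(\chi-t)-(D-(t-R_t))$.
\end{proof}

We can now transfer the splitting \eqref{split} to the interacting kernel.

\begin{lemma}\label{bubble}
On a good interval, $b_t<C_0At^\delta$.
\end{lemma}

\begin{proof}
Fix $x$ and let $f=S_t(x,\cdot)\ge0$. By Lemma \ref{chi}, $\|f\|_1=\chi_t(x)\le2t$ and $1/\chi_t\le2/t$. We use \eqref{riccati}, then Lemma \ref{operator} and $R_t\preceq(1+L)^{-1}$:
\[
t\,\partial_t\|f\|_2^2\le2\la f,S_t\chi_t^{-1}f\ra\le\frac4t\la f,S_tf\ra\le48\eps\|f\|_2^2+\frac4t\la f,(1+L)^{-1}f\ra .
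\]
Now apply \eqref{split} with $s=\delta t/16$. Since $48\eps\le\delta/4$ and $s^{\delta-1}\le16\delta^{-1}t^{\delta-1}$, we find
\[
t\,\partial_t\|f\|_2^2\le\frac\delta2\|f\|_2^2+\frac{256}\delta At^\delta .
\]
The function $C_0At^\delta$ solves the corresponding equation. Therefore $t^{-\delta/2}(\|f\|_2^2-C_0At^\delta)$ is nonincreasing. It is negative at $t_0$ by Lemma \ref{initial}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
The inequalities \eqref{good} are strict at $t_0$. By Lemmas \ref{chi} and \ref{bubble}, they are strict on every good interval. On such an interval $|\partial_tr_t|\le2/t^2$, so the solution cannot blow up. By continuity, $[t_0,T]$ is good for every $a\in[-2\eps,2\eps]^V$.

Let $\mathcal Q$ be the set of those $a\in[-2\eps,2\eps]^V$ that are invariant under the automorphisms of the network. It is nonempty, compact and convex. For $a\in\mathcal Q$, uniqueness in \eqref{flow} shows that $r_t$ and $\chi_t$ are invariant. The map
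\[
a\longmapsto a-\log(\chi_T/T)
\]
is continuous, and by Lemma \ref{chi} it sends $\mathcal Q$ into itself. Brouwer's theorem provides a fixed point, for which $\chi_T=T$. We take this $a$ and set $r=r_T$. Then \eqref{conclusion} follows from Lemmas \ref{operator} and \ref{bubble}.

For $t_0\le t\le T$, put $S'=S_t$ and $S''=\int_t^T\partial_uS_u\,du$. By \eqref{riccati} and the Cauchy--Schwarz inequality,
\[
0\le S''(x,y)\le\int_t^T\frac{2b_u}{u^2}\,du\le\frac{2C_0}{1-\delta}At^{\delta-1}.
\]
With Lemma \ref{operator}, this proves \eqref{splitint} for these $t$. For $t<t_0$, put $S'=(t/t_0)S_{t_0}$. Since $t_0\|L\|\le\eps$, we have $\|R_{t_0}/t_0-R_t/t\|\le\eps$, and the first bound in \eqref{splitint} follows. For the second, we use $0\le S''\le S_{t_0}+(S_T-S_{t_0})$, Lemma \ref{initial}, and the last display at time $t_0$.
\end{proof}

\begin{remark}
The bare mass contains the expected counterterms. An integration by parts gives $\E_r\big(\phi_y\,(L\phi+r\phi+\lambda\phi^3)_x\big)=1_{x=y}/\mu_x$. Integrating in $y$, and using $S1=T$ and \eqref{tree}, one finds
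\[
0\le r(x)-\frac1T+3\lambda S(x,x)\le6\lambda^2\int S(x,z)^3d\mu(z).
\]
The term $3\lambda S(x,x)$ corresponds to Wick ordering, and the right side is the sunset diagram.
\end{remark}

\section{$\Phi^4$ fields on the carpet}

\subsection{Definition and existence of the field}

\begin{proof}[Proof of Theorem \ref{main}]
Lattice approximations exist by Proposition \ref{existapprox}. Fix one, with constant $A$, and set $g_0=10^{-6}\delta^4/A$ and $T=1/m$. If $g\le g_0$, then $\eps=3072\,\delta^{-3}Ag\le\delta/200$. Theorem \ref{finite} gives a bare mass $r_n$ on each $V_n$, and \eqref{rencond} holds. We regard the field $\phi_n$ as a function on $K$. We write $S_n$ for its covariance operator, $R_t^n=(t^{-1}+L_n)^{-1}$, and $f_n=E_nf$. Note that $\phi_n(f)=\phi_n(f_n)$, and that $E_n$ preserves positivity and contracts every $L^p$ norm.

{\bf Step 1: Tightness.} Since $S_n1=T$, the Schur test gives $\|S_n\|\le T$. By \eqref{gauss},
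\begin{equation}\label{mom1}
\E\phi_n(f)^{2k}\le(2k-1)!!\,\big(T\|f\|_2^2\big)^k.
\end{equation}
Using \eqref{splitint} instead, we get for $0<t\le T$
\begin{equation}\label{mom2}
\E\phi_n(f)^{2k}\le(2k-1)!!\,\big(2t\|f\|_2^2+Ct^{1-d/2}\|f\|_1^2\big)^k.
\end{equation}
Take $k=1$ and $f=p_t(x,\cdot)$, so that $\|f\|_1=1$ and $\|f\|_2^2\le A_0t^{-d/2}$. Integration in $x$ gives $\E\|P_t\phi_n\|_2^2\le Ct^{1-d/2}$ for $t\le T$. The left side is nonincreasing in $t$. Hence
\[
\E\|\phi_n\|_{H^{-\alpha}}^2=\frac1{\Gamma(\alpha)}\int_0^\infty t^{\alpha-1}e^{-t}\,\E\|P_{t/2}\phi_n\|_2^2\,dt
\]
is bounded in $n$ when $\alpha>d/2-1$. The embedding $H^{-\alpha}\subset H^{-\alpha'}$ is compact for $\alpha<\alpha'$, and tightness follows.

{\bf Step 2: Moments and covariance.} Pass to a subsequence that converges in law to $\Phi$. The variable $\Phi(f)$ is defined when $f$ is a finite combination of eigenfunctions. By \eqref{mom1}, the definition extends continuously to all $f\in L^2$, and $\phi_n(f)\to\Phi(f)$ in law, with convergence of all moments. Thus $\Phi$ satisfies \eqref{mom1} and \eqref{mom2}. Its law is even, and summing the exponential series gives property (1). The operators $S_nE_n$ converge weakly to $S$, and $R^n_TE_n\to R_T$ strongly. Property (2) therefore follows from \eqref{conclusion}.

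{\bf Step 3: The fourth cumulant.} Let $f\ge0$ be bounded and nonzero. By \eqref{splitint}, $\la f_n,S_nf_n\ra\ge\la f_n,R_t^nf_n\ra-13\eps t\|f\|_2^2$. Letting $n\to\infty$, we get
\begin{equation}\label{lower}
\la f,Sf\ra\ge\la f,R_tf\ra-\frac t{10}\|f\|_2^2,\qquad0<t\le T .
\end{equation}
Since $t^{-1}R_tf\to f$ as $t\to0$, it follows that $\la f,Sf\ra>0$. By \eqref{conclusion}, $9\lambda b\le\frac32\eps\le\frac12$. So \eqref{k4} and H\"older's inequality give
\[
-\kappa_4(\Phi(f))\ge3\lambda\liminf_n\|S_nf_n\|_4^4\ge3\lambda\frac{\la f,Sf\ra^4}{\|f\|_{4/3}^4}>0 .
\]
Finally, $S_n$ and $R^n_T$ have norm at most $T$ on every $L^p$. Interpolation between $L^2$ and $L^\infty$ gives $\|S_n-R_T^n\|_{4\to4}\le C\sqrt g\,T$. Together with \eqref{k4}, this yields
\[
\big|\kappa_4(\phi_n(f))+6\lambda\|R_T^nf_n\|_4^4\big|\le C\lambda\sqrt g\,T^4\|f\|_4^4 .
\]
The functions $R^n_Tf_n$ are uniformly bounded and converge to $R_Tf$ in $L^2$, hence in $L^4$. This completes the proof of property (3).
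\end{proof}

\subsection{Regularity of the field}

In this subsection the constants may depend on $m$.

\begin{remark}
The field is at least as singular as the free field. On the carpet, $p_u(x,x)\ge cu^{-d_s/2}$ for $u\le1$ by \cite{BB,BBKT}. Hence $f=p_u(x,\cdot)$ satisfies $\la f,Lf\ra\le u^{-1}p_u(x,x)\le Cu^{-1}\|f\|_2^2$. Apply \eqref{lower} with $t$ a small multiple of $u$, and use $R_t\succeq t-t^2L$. With \eqref{mom2}, this gives for small $u$
\[
cu^{1-d_s/2}\le\E\,\Phi(p_u(x,\cdot))^2\le Cu^{1-d/2}.
\]
When $d_s\ge2$, the number $d$ in Theorem \ref{main} can be chosen arbitrarily close to $d_s$.
\end{remark}

The argument of \cite{BL} for fractional Gaussian fields now applies to the fractional integrals of $\Phi$. It uses the estimate
\begin{equation}\label{holder}
\|p_t(x,\cdot)-p_t(y,\cdot)\|_1\le C\big(|x-y|\,t^{-1/d_w}\big)^\gamma,\qquad0<t\le1 .
\end{equation}
On the carpet, \eqref{holder} holds for some $\gamma>0$ as a consequence of the parabolic Harnack inequality \cite{BB}.

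\begin{proposition}
Suppose that $H=(s+\frac12-\frac d4)d_w$ belongs to $(0,\gamma)$. Then the field $X=(1+L)^{-s}\Phi$, defined by
\[
X(x)=\frac1{\Gamma(s)}\int_0^\infty t^{s-1}e^{-t}\,\Phi(p_t(x,\cdot))\,dt,
\]
has a modification that is H\"older continuous of every order less than $H$.
\end{proposition}

\begin{proof}
By \eqref{heat}, $\|P_{t/2}f\|_2\le Ct^{-d/4}\|f\|_1$ for $t\le1$. So \eqref{mom2} gives, for every $q<\infty$ and $t>0$,
\[
\|\Phi(P_{t/2}f)\|_{L^q(\mathbb P)}\le C_q(t\wedge1)^{1/2-d/4}\|f\|_1 .
\]
Since $H>0$, the choice $f=p_{t/2}(x,\cdot)$ shows that the integral defining $X(x)$ converges in $L^q(\mathbb P)$. Next take $f=p_{t/2}(x,\cdot)-p_{t/2}(y,\cdot)$, whose $L^1$ norm is at most $2$ and is nonincreasing in $t$. Let $\theta=|x-y|\le1$. Cutting the integral at $\theta^{d_w}$ and at $1$, and using \eqref{holder}, we obtain
\[
\|X(x)-X(y)\|_{L^q(\mathbb P)}\le C_q\Big(\int_0^{\theta^{d_w}}t^{\frac H{d_w}-1}dt+\theta^\gamma\int_{\theta^{d_w}}^1t^{\frac{H-\gamma}{d_w}-1}dt+\theta^\gamma\Big)\le C_q'\theta^H .
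\]
The covering numbers of $K$ grow polynomially and $q$ is arbitrary, so Kolmogorov's criterion gives the result.
\end{proof}

Replacing $d$ by $d_s$ in the formula for $H$ gives $(s+\frac12)d_w-\frac{d_h}2$. This is the Hurst parameter of \cite{BL} for the Gaussian field of order $s+\frac12$.

\section{Generalization to other spaces: ultracontractive semigroups}

Let $(M,\mu)$ be a probability space. Let $P_t=e^{-tL}$ be a strongly continuous self-adjoint semigroup on $L^2(M,\mu)$, with a measurable symmetric kernel $p_t\ge0$ that satisfies \eqref{heat} for some $d_s>0$. We assume no metric, no locality and no continuity of the kernel.

\begin{theorem}\label{general}
If $d_s<4$, then Theorem \ref{main} holds with $K$ replaced by $M$.
\end{theorem}

\begin{proof}
Lemma \ref{splitfree}, Proposition \ref{existapprox} and the proof of Theorem \ref{main} use only \eqref{heat}. If $L^2(M,\mu)$ has finite dimension, the map $F$ in Proposition \ref{existapprox} is made of all the eigenfunctions.
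\end{proof}

For instance, the Sierpi\'nski gasket $G$ has $d_s=\ln9/\ln5$ by \cite{BP}, and spectral dimensions add under products. With $\mathbb T$ the circle, the theorem applies to $G\times\mathbb T^2$, where $d_s\approx3.37$, and to $G\times G\times\mathbb T$, where $d_s\approx3.73$. It also applies to symmetric uniformly elliptic operators in divergence form on $\mathbb T^3$ with bounded measurable coefficients.

The constants in Theorem \ref{finite} do not depend on the total mass of the network. We can therefore add an infinite time direction.

\begin{theorem}\label{cylinder}
Suppose that $M$ satisfies \eqref{heat} with $d_s<3$, and let $1+\max(d_s,2)<d<4$. Equip $\R\times M$ with the operator $-\partial_u^2+L$. There are $g_0,C>0$ with the following property. For $\lambda>0$ and $m\ge1$ with $g=\lambda m^{d/2-2}\le g_0$, there is a field $(\Phi(f))_{f\in L^2(\R\times M)}$ that is a limit, in the sense of finite dimensional distributions, of lattice fields \eqref{formal}. It satisfies properties (1)--(3) of Theorem \ref{main}, with $f$ also integrable in (3). Its law is invariant under time translations and under the reflection $\Theta f(u,x)=f(-u,x)$. It is reflection positive:
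\[
\E\big[F(\Phi(f_1),\dots,\Phi(f_k))\,F(\Phi(\Theta f_1),\dots,\Phi(\Theta f_k))\big]\ge0
\]
for every bounded continuous real $F$ and all $f_1,\dots,f_k$ supported in $\{u\ge0\}$.
\end{theorem}

\begin{proof}
Let $(V_n)$ be a lattice approximation of $M$ of dimension $d'=d-1$. For $s>0$ we have
\[
2\|f\|_2^2\le s\la f,(1+L_n)f\ra+s^{-1}\la f,(1+L_n)^{-1}f\ra .
\]
So \eqref{split}, in dimension $d'$, gives
\[
\|f\|_2^2\le s\la f,(1+L_n)f\ra+As^{-d'/2}\|f\|_1^2
\]
for $s\le1$, and this inequality is trivial for $s>1$. Optimizing in $s$ gives the Nash inequality $\|f\|_2^{2+4/d'}\le C\la f,(1+L_n)f\ra\|f\|_1^{4/d'}$. By \cite[Theorem 2.1]{CKS}, it implies that the heat kernel of $V_n$ is at most $Ct^{-d'/2}$ for $t\le1$, uniformly in $n$.

Let $I_n$ be the network of the dyadic intervals of length $2^{-n}$ in $[-n,n)$, joined in a cycle by conductances $2^n$. Its heat kernel is at most $Ct^{-1/2}$ for $t\le1$, and its semigroup converges strongly to $e^{t\partial_u^2}$. Give $I_n\times V_n$ the product masses and the sum of the two operators. Its heat kernel is at most $Ct^{-d/2}$ for $t\le1$, so the proof of Lemma \ref{splitfree} gives \eqref{split} uniformly in $n$. By the Trotter--Kato theorem, strong convergence of resolvents is equivalent to that of semigroups, and the latter passes to tensor products. Thus both conditions of Definition \ref{approx} hold for $I_n\times V_n$, with functions extended by zero outside $[-n,n)\times M$.

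Apply Theorem \ref{finite} to these networks. By \eqref{mom1} and a diagonal argument, the finite dimensional distributions converge along a subsequence. Steps 2 and 3 of the proof of Theorem \ref{main} then give properties (1)--(3).

The bare masses are invariant under the rotations and reflections of $I_n$. Testing against functions with bounded support in time, we see that the limit is invariant under $\Theta$ and under dyadic translations. By continuity in $L^2$, it is invariant under all translations.

Finally, let $\phi^+$ and $\phi^-$ be the restrictions of $\phi$ and $\Theta\phi$ to positive times. The lattice density has the form
\[
W(\phi^+)\,W(\phi^-)\exp\Big(\sum_zc_z\phi^+_z\phi_z^-\Big),\qquad c_z\ge0,
\]
because each edge between the two halves joins a cell to its mirror image. Expanding the exponential writes $\E[F(\phi^+)F(\phi^-)]$ as a sum of squares with nonnegative coefficients. The inequality passes to the limit.
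\end{proof}

In particular, $\R\times G\times G$ carries a stationary, reflection positive, non-Gaussian $\Phi^4$ field, in space-time spectral dimension $1+2\ln9/\ln5\approx3.73$.

\end{document}
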